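# Whitney's extension problem with polynomial dependence on the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $m\ge2$. We prove the finiteness principle for $C^{m-1,1}(\mathbb R^n)$ with constant $O_m(n^{3m})$, and we construct linear extension operators of norm $O_m(n^{5m})$ for arbitrary subsets of $\mathbb R^n$. The best previous bounds were at least exponential in $n$, even for $m=2$. We also show that the finiteness constant must grow at least like $\sqrt n$. Finally, we prove a conjecture of Carruth, Frei-Pearson, Israel and Klartag on the finiteness number $2^D$.

## 1. Introduction

Let $m\ge 2$. Let $\mathcal P$ be the space of polynomials of degree at most $m-1$ on $\mathbb R^n$, and put $D=\dim\mathcal P=\binom{m+n-1}{n}$. Tensors carry the Euclidean norm. For $F\in C^{m-1,1}(\mathbb R^n)$, let $\|F\|$ be the Lipschitz constant of $\nabla^{m-1}F$. This is within a factor $\sqrt{(m-1)!}$ of the seminorm in [CFI, CFIK]. The space $C^{m-1,1}(E)$ of restrictions to $E\subset\mathbb R^n$ carries the trace seminorm $\|f\|_E=\inf\{\|F\|:F|_E=f\}$.

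Call $f:E\to\mathbb R$ **$k$-consistent** if, for every $S\subset E$ with $\#S\le k$, some $F$ with $\|F\|\le1$ agrees with $f$ on $S$. Call a pair $(k^\#,C^\#)$ **valid** if every $k^\#$-consistent function, on any $E\subset\mathbb R^n$, has an extension with $\|F\|\le C^\#$. The finiteness principle says that a valid pair exists.

### Previous results

Below, "poly" denotes a polynomial with absolute degree and coefficients.

- Shvartsman [S1] proved the case $m=2$, with $k^\#=3\cdot2^{n-1}$ and $C^\#=e^{O(n)}$.
- Fefferman [F1, F2] proved the general case and constructed linear extension operators. His constants are $\exp(2^D\operatorname{poly}(D))$.
- Bierstone and Milman [BM], and Shvartsman [S2], obtained $k^\#=2^D$ with $C^\#$ doubly exponential in $D$.
- Carruth, Frei-Pearson and Israel [CFI, Theorems 1.3 and 1.4] proved that there is a valid pair with $k^\#,C^\#\le\exp(\operatorname{poly}(D))$, and a linear extension operator of norm at most $\exp(\operatorname{poly}(D))$. To my knowledge these are the best general bounds.
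- Fefferman and Klartag [FK] showed that $C^\#\ge1+c_0$ when $m=n=2$, for some $c_0>0$ and every $k^\#$.
- Chang [C] obtained a bound polynomial in $n$ for the easier problem in which whole Taylor polynomials are prescribed on $E$.

The paper [CFI] leaves open whether its exponential bound is optimal, and asks for a lower bound on $C^\#$ that grows with $n$ or $m$. The paper [CFIK] conjectures that $k^\#=2^D$ and $C^\#=\exp(\operatorname{poly}(D))$ can be achieved together. That question is repeated in [CFI].

### New results

**Theorem 1.** For each $m\ge2$ there is $C(m)$ such that the following hold for all $n$.

(a) There is a valid pair with $C^\#\le C(m)\,n^{3m}$ and $k^\#\le\exp\big(C(m)D\log^2(2n)\big)$.

(b) Every $E\subset\mathbb R^n$ admits a linear extension operator $T:C^{m-1,1}(E)\to C^{m-1,1}(\mathbb R^n)$ with $\|Tf\|\le C(m)\,n^{5m}\|f\|_E$.

**Theorem 2.** For $m,n\ge2$, every valid pair has $C^\#\ge c(m)\sqrt n$, where $c(m)>0$.

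**Theorem 3.** There is a valid pair with $k^\#=2^D$ and $C^\#\le\exp(\operatorname{poly}(D))$, uniformly in $m$ and $n$.

So for fixed $m$, the best finiteness constant lies between two positive powers of $n$. I do not determine the exponent, track $C(m)$, or obtain a polynomial constant with $k^\#=2^D$. Theorems 1 and 2 use only classical tools. Theorem 3 also uses [CFI, Theorem 1.3], as stated above.

### The idea

The organizing idea resembles one of Biewer, D'Argenio and Hermanns [BDH]. They study a requirement on *pairs* of runs of a program: nearby inputs must give nearby outputs. They fix a standard behaviour, form the largest behaviour compatible with it, and test *single* runs against that reference.

Whitney's compatibility condition is likewise a requirement on pairs, namely pairs of jets. On each ball we fix a standard, which is a coset $P_B+V_B$ in $\mathcal P$. At each point we take the largest set of jets that lie in this coset and pass all tests of bounded size. Jets chosen independently from these sets are automatically compatible, down to a scale at which the standard must be renewed.

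No theorem of [BDH] is used, and this framework has independent precedents in Whitney theory. The test sets and the stopping-time scheme are due to Fefferman [F1]. Transverse subspaces and their duality with ideals are used in [CFIK, CFI].

Two things are new here. First, we choose each standard to be as nearly translation- and dilation-invariant as possible. A determinant potential then shows that only $O_m(D\log 2n)$ renewals occur. Second, each renewal costs an additive term rather than a factor.

## 2. Preliminaries

In Sections 2–6, $C$ and the constants in $\lesssim$ depend only on $m$. Note that $D\lesssim n^{m-1}$. The Leibniz and chain rules for tensors have constants independent of $n$, because $|A\otimes B|=|A||B|$. Balls are closed.

Let $J_xF\in\mathcal P$ be the Taylor polynomial of $F$ at $x$. Put
$$|P|_{x,\delta}^2=\sum_{j<m}\delta^{2(j-m)}|\nabla^jP(x)|^2,\qquad \mathcal B(x,\delta)=\{P:|P|_{x,\delta}\le1\}.$$
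Let $\pi_{x,j}P$ be the part of $P$ that is homogeneous of degree $j$ about $x$. These are orthogonal projections for every norm $|\cdot|_{x,\delta}$.

For a unit vector $u$, the operator $\delta\partial_u$ has norm at most $1$ for $|\cdot|_{x,\delta}$. Translations are exponentials of such operators. For $r\le\delta$ we therefore have
$$|P|_{x,\delta}\le|P|_{x,r}\le(\delta/r)^m|P|_{x,\delta},\qquad |P|_{y,\delta}\le e^{|x-y|/\delta}|P|_{x,\delta}.\tag{1}$$
We use (1) without comment. Taylor's theorem gives
$$|J_xF-J_yF|_{y,\delta}\le2\|F\|\qquad(\delta\ge|x-y|).\tag{2}$$

Fix a smooth cutoff $\chi(z)=\omega(|z|^2)$ with values in $[0,1]$, equal to $1$ for $|z|\le\frac12$ and to $0$ for $|z|\ge\frac34$. Then $|\nabla^j\chi|\lesssim n^{j/2}$ for $j\le m$.

For finite $E$, define the convex set of jets that pass all tests of size $k$:
$$\Gamma_k(x,f)=\bigcap_{S\subset E,\ \#S\le k}\{J_xF:\ F|_S=f|_S,\ \|F\|\le1\}.$$
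The following facts are standard [F1, CFIK].

**Lemma 4.**

(a) If $f$ is $(D+1)k$-consistent, then $\Gamma_k(x,f)\neq\emptyset$.

(b) If $\delta\ge|x-y|$, then $\Gamma_{(D+1)k}(x,f)\subset\Gamma_k(y,f)+2\mathcal B(y,\delta)$.

(c) If $P\in\Gamma_k(x,0)\cap\mathcal B(x,\delta)$ and $|u|=1$, then $J_x\big(\delta^{-1}\langle u,\cdot-x\rangle P\big)\in Cn^{m/2}\,\Gamma_k(x,0)$.

*Proof.* Part (a) is Helly's theorem.

For (b), let $P\in\Gamma_{(D+1)k}(x,f)$. Intersect each set defining $\Gamma_k(y,f)$ with $P+2\mathcal B(y,\delta)$. By (2), any $D+1$ of the resulting sets meet. Apply Helly's theorem.

For (c), given $S$, take $\varphi$ with $\varphi|_S=0$, $\|\varphi\|\le1$ and $J_x\varphi=P$. On $B(x,\delta)$ we have $|\nabla^j\varphi|\lesssim\delta^{m-j}$ for $j<m$, and $|\nabla^m\varphi|\le\sqrt n$ almost everywhere. The function $\chi((\cdot-x)/\delta)\,\delta^{-1}\langle u,\cdot-x\rangle\varphi$ vanishes on $S$, has the required jet, and has seminorm $\lesssim n^{m/2}$. ∎

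The next lemma uses high powers of bump functions, a device from Lipschitz extension theory (compare [JLS]).

**Lemma 5.** Let $B$ be a ball and let $r:B\to(0,\infty)$ be $\frac18$-Lipschitz. There are finitely many balls $B_i=B(y_i,r_i)$, with $y_i\in B$ and $r_i=r(y_i)$, and a nonnegative $C^m$ partition of unity $(\theta_i)$ near $B$, with $\theta_i$ supported in $B_i$, such that
$$\sum_i|\nabla^j\theta_i(z)|\lesssim (n/r(z))^j\qquad(z\in B,\ j\le m).$$

*Proof.* Take a maximal family of points $y_i$ for which the balls $B(y_i,r_i/8)$ are disjoint. By maximality, the balls $B(y_i,r_i/2)$ cover $B$. If $z\in B\cap B_i$, then $\frac89r(z)\le r_i\le\frac87r(z)$. Comparing volumes shows that $z$ lies in at most $12^n$ of the $B_i$.

Put $\psi_i=(1-|\cdot-y_i|^2/r_i^2)_+$ and $p=n+m$. On $B$ we have $\sum\psi_i^p\ge(3/4)^p$. Inside $B_i$ we have $|\nabla\psi_i|\le2/r_i$ and $|\nabla^2\psi_i|=2\sqrt n/r_i^2$. Hence $|\nabla^j\psi_i^p|\lesssim(n/r_i)^j\psi_i^{p-j}$. Hölder's inequality gives
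$$\sum\psi_i^{p-j}\le12^{nj/p}\Big(\sum\psi_i^p\Big)^{1-j/p}\le16^j\sum\psi_i^p .$$
Set $\theta_i=\psi_i^p/\sum_l\psi_l^p$ and apply the quotient rule. ∎

## 3. A long stable window of scales

Fix $x$ and write $|P|_t=|P|_{x,e^{-t}}$. Call a projection on $\mathcal P$ *graded* if it commutes with all $\pi_{x,j}$ and is orthogonal for $|\cdot|_0$. It is then orthogonal for every $|\cdot|_t$.

The next lemma finds one graded projection that separates the short and long directions of many convex sets, over many scales.

**Lemma 6.** Let $N\ge1$, let $p_0\ge\dots\ge p_N$ be seminorms on $\mathcal P$, and let $t_0<\dots<t_N$. There are indices $a\le b$ with
$$b-a+1\ge\frac{N+1}{mD+1}$$
and a graded projection $Q$ with the following property. Put
$$d(t)=\min(t-t_a,\ t_b-t),\qquad \eta(t)=C\sqrt{ND}\,e^{-d(t)/2}.$$
Whenever $a\le g\le b$, $d(t)\ge1$ and $P\in\mathcal P$:

**(S)** $|QP|_t\le\eta(t)\,(p_g(P)+|P|_t)$.

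**(L)** There is $P'\in\mathcal P$ with $p_g(P')+|P'-(I-Q)P|_t\le\eta(t)|P|_t$.

*Proof.* Work in the Hilbert space $(\mathcal P,|\cdot|_0)$. Let $W=\sum_j(m-j)\pi_{x,j}$, so that $I\le W\le mI$ and $|P|_t=|e^{tW}P|_0$.

By John's theorem there are positive semidefinite $A_g$ with $p_g(P)^2\le\langle A_gP,P\rangle\le Dp_g(P)^2$. Define
$$G_g(t)=e^{-tW}\Big(\sum_{i\ge g}A_i\Big)e^{-tW},\qquad \Theta_g(t)=I-(I+G_g(t))^{-1},\qquad s_g(t)=\operatorname{tr}(W\Theta_g(t)).$$
For $v=e^{tW}P$ we have
$$p_g(P)^2\le\langle G_g(t)v,v\rangle\le(N+1)D\,p_g(P)^2.\tag{3}$$
Also $0\le\Theta_g\le I$, and $\Theta_g(t)$ is nonincreasing in $g$ in the operator order. Hence $s_g(t)\in[0,mD]$ is nonincreasing in $g$.

*Identities for fixed $g$.* Differentiating in $t$ gives
$$\Theta'=-\Theta W(I-\Theta)-(I-\Theta)W\Theta.$$
Thus $s'=-2\nu$, where
$$\nu=\|\Theta^{1/2}W(I-\Theta)^{1/2}\|_{HS}^2=\operatorname{tr}\big(W^2\Theta(I-\Theta)\big)+\tfrac12\|[W,\Theta]\|_{HS}^2 .$$
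In particular,
$$\|\Theta'\|\le2\sqrt\nu,\qquad\|\Theta(I-\Theta)\|\le\nu,\qquad\|[W,\Theta]\|_{HS}\le\sqrt{2\nu}.\tag{4}$$

Expand in principal minors, in an orthonormal eigenbasis of $W$:
$$\det(I+G(t))=\sum_{i=0}^{mD}c_ie^{-2it},\qquad c_i\ge0.$$
The logarithmic derivative of the left side is $-2s(t)$. Therefore $s(t)$ and $\nu(t)$ are the mean and variance of the probability distribution $\mu_t(i)\propto c_ie^{-2it}$. Moreover,
$$\partial_t\mu_t(i)=-2(i-s(t))\,\mu_t(i).\tag{5}$$

*The window.* The sequence $s_g(t_g)$ is nonincreasing. By the pigeonhole principle, there are an integer $k$ and an interval of indices $[a,b]$ of the stated length on which this sequence is within $\frac12$ of $k$. By monotonicity in both variables, $|s_g(t)-k|\le\frac12$ for all $g\in[a,b]$ and $t\in[t_a,t_b]$.

For an integer $l\ge1$, integrating (5) gives
$$\mu_t(k+l)\le e^{-(2l-1)d(t)}\mu_{t_a}(k+l),\qquad \mu_t(k-l)\le e^{-(2l-1)d(t)}\mu_{t_b}(k-l).$$
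If $d\ge1$, then $l^2e^{-(2l-1)d}\le e^{-d}$. So $\sum_i(i-k)^2\mu_t(i)\le2e^{-d(t)}$ when $d(t)\ge1$, and hence
$$\nu_g(t)\le2e^{-d(t)},\qquad|s_g(t)-k|\le2e^{-d(t)}.\tag{6}$$

*The projection.* Let $t_*=(t_a+t_b)/2$. If $d(t_*)<1$, there is nothing to prove. Otherwise consider $\Theta=\Theta_a(t_*)$ and $\nu=\nu_a(t_*)$.

By (4), the spectrum of $\Theta$ is within $\sqrt\nu$ of $\{0,1\}$. Distinct eigenvalues of $W$ differ by at least $1$, so $\Theta$ is within $\sqrt{2\nu}$ of $\sum_j\pi_{x,j}\Theta\pi_{x,j}$. Round the eigenvalues of this last operator to $0$ or $1$. This gives a graded projection $Q$ with $\|\Theta-Q\|\le4\sqrt\nu$.

For $g\in[a,b]$, the operator $\Theta_a(t_*)-\Theta_g(t_*)$ is positive semidefinite. Its norm is therefore at most $s_a(t_*)-s_g(t_*)\le4e^{-d(t_*)}$. Integrating $\|\Theta_g'\|\le2\sqrt{\nu_g}$ between $t$ and $t_*$, and using (6), we obtain
$$\|\Theta_g(t)-Q\|\lesssim e^{-d(t)/2}\qquad(d(t)\ge1).\tag{7}$$

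Finally, write $\Theta=\Theta_g(t)$, $G=G_g(t)$, $\nu=\nu_g(t)$, $v=e^{tW}P$ and $v'=(I-\Theta)v$. By (4),
$$|\Theta v|_0^2=\langle\Theta(I-\Theta)Gv,v\rangle\le\nu\langle Gv,v\rangle,\qquad\langle Gv',v'\rangle=\langle\Theta(I-\Theta)v,v\rangle\le\nu|v|_0^2 .$$
Together with (3), (6) and (7), these give (S), and (L) with $P'=e^{-tW}v'$. ∎

## 4. The tree of balls

Let $E$ be finite. We will choose an integer $N$ and constants $R_0,R$ in this section. A constant $c\in(0,\frac18]$ will be chosen in Section 5. No estimate in this section depends on $c$.

For $0\le g\le N+1$, put
$$\sigma_g(x)=\Gamma_{(D+1)^{N+1-g}}(x,0).$$
These symmetric convex sets increase with $g$. By Lemma 4(b),
$$\sigma_g(x)\subset\sigma_{g+1}(y)+2\mathcal B(y,\delta)\qquad(|x-y|\le\delta).\tag{8}$$
The same holds for $|x-y|\le4\delta$, with $2$ replaced by $C$.

The root, of generation $0$, is a ball $B(x_0,\delta_0)$ with $E\subset B(x_0,\delta_0/2)$. Fix $\rho_0\in(0,\delta_0)$ so small that a ball of radius $\rho_0$ contains at most one point of $E$. A ball of the tree is a **leaf** if its radius is at most $\rho_0$.

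Let $B=B(x,\delta)$ be a non-leaf of generation $g<N$. Call a subspace $V\subset\mathcal P$ **admissible** for $B$ if it satisfies both of the following.

**(A1)** For each $y\in B$ there is a linear map $L_y:\mathcal P\to\mathcal P$ with
$$(I-L_y)\mathcal P\subset V,\qquad L_y\mathcal B(y,\delta)\subset R_0\mathcal B(y,\delta)\cap N^{-1}\sigma_{g+1}(y).$$

**(A2)** $V\cap\big(\sigma_{g+1}(x)+\mathcal B(x,\delta)\big)\subset R_0\mathcal B(x,\delta)$.

The **defect** of $V$ is
$$\operatorname{def}(V)=\sup\{\operatorname{dist}(\pi_{y,j}P,V):\ |y-x|\le2\delta,\ j<m,\ P\in V\cap\mathcal B(x,\delta)\},$$
with distance measured in $|\cdot|_{x,\delta}$.

Choose an admissible $V_B$ whose defect is within $\rho_0/\delta_0$ of the infimum over admissible subspaces. If none is admissible, put $V_B=\mathcal P$ and $L_y=0$. In both cases (A1) holds.

Call $(z,r)$, with $z\in B$ and $0<r\le\delta$, a **violation** for $B$ if
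$$V_B\cap\big(\sigma_{g+2}(z)+\mathcal B(z,r)\big)\not\subset R\,\mathcal B(z,r).$$
Define
$$\rho(y)=\max\Big(\rho_0,\ \sup\{2r-|y-z|:(z,r)\text{ is a violation}\}\Big).$$
This function is $1$-Lipschitz and takes values in $[\rho_0,2\delta]$. The pair $(y,\rho(y))$ is never a violation, since that would give $\rho(y)\ge2\rho(y)$.

The **children** of $B$ are the balls given by Lemma 5 for the radius function $c\rho$.

**Proposition 7.** There are $R_0,R,C_0$, depending only on $m$, such that for $N=\lceil C_0D\log(2n)\rceil$ every ball of generation $N$ is a leaf.

*Proof.* Suppose that $B_g=B(x_g,\delta_g)$, $0\le g\le N$, is a branch of non-leaves. Then $\delta_{g+1}\le\delta_g/4$. Pick $x\in B_N\setminus E$, so that $|x-x_g|\le2\delta_g$ for all $g$.

For $g<N$, the function $\rho$ of $B_g$ satisfies $c\rho(x_{g+1})=\delta_{g+1}>\rho_0$. Hence some violation $(z,r)$ for $B_g$ has $2r-|x_{g+1}-z|\ge4\delta_{g+1}$. This violation satisfies
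$$\delta_{g+1}\le r\le\delta_g,\qquad|z-x|\le4r.\tag{9}$$

Since $x\notin E$, the set $\sigma_g(x)$ is absorbing, so its gauge $p_g$ is a seminorm. Apply Lemma 6 with $t_g=-\log\delta_g$, noting that $t_{g+1}-t_g\ge1$. Put
$$\tau=t_b-t_a,\qquad t_*=\tfrac12(t_a+t_b),\qquad\beta=n^{m/2}\sqrt{ND}\,e^{-\tau/4},$$
$$h=\lceil C_1\log(2nN)\rceil,\qquad\varepsilon=n^{m/2}N^2De^{-h/4}.$$
Taking $C_1$ large makes $h\ge3$ and makes $\varepsilon$ smaller than any prescribed constant depending on $m$. The implied constants in Steps 1–4 do not depend on $C_0$, $C_1$ or $R$.

**Claim.** If $a+h\le g<b-h$, then $t_{g+1}-t_g>\tau/(8m)$.

Fix such a $g$. Then $g+3\le b$, $\tau\ge2h$, and $d(t)\ge h$ on $[t_g,t_{g+1}]$. For $t$ in this interval,
$$N\sqrt D\,\eta(t)\lesssim\varepsilon,\qquad\beta e^{\tau/8}\le\varepsilon .$$
For such $t$, property (S) also gives
$$P\in\sigma_{g+3}(x)+C\mathcal B(x,e^{-t})\ \Longrightarrow\ |QP|_t\lesssim1+\varepsilon|P|_t.\tag{10}$$
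Write $\eta=\eta(t_g)$ and $V_*=Q\mathcal P$.

*Step 1: $V_*$ is admissible for $B_g$.* Let $P\in V_*\cap(\sigma_{g+1}(x_g)+\mathcal B(x_g,\delta_g))$. By (8) and (10), $|P|_{t_g}\lesssim1+\varepsilon|P|_{t_g}$. So $|P|_{t_g}\lesssim1$, which gives (A2) for large $R_0$.

For (A1), fix $y\in B_g$ and an orthonormal basis $(e_i)$ for $|\cdot|_{t_g}$. By (L) and (8), we can define a linear map $U$ with
$$Ue_i\in2\eta\,\sigma_{g+1}(y),\qquad|Ue_i-(I-Q)e_i|_{t_g}\lesssim\eta.$$
Then $\|Q+U-I\|\le C\eta\sqrt D\le\frac12$, and $U$ maps the unit ball into $2\eta\sqrt D\,\sigma_{g+1}(y)$.

Set $L_y=U(Q+U)^{-1}$. The map $I-L_y=Q(Q+U)^{-1}$ has range $V_*$. Also
$$L_y\mathcal B(y,\delta_g)\subset C\mathcal B(y,\delta_g)\cap C\varepsilon N^{-1}\sigma_{g+1}(y).$$
This proves (A1), and we now fix $R_0$.

*Step 2: $\operatorname{def}(V_*)\lesssim\beta$.* We work at the middle of the window, where the errors are smallest. Let $\delta_*=e^{-t_*}$, let $|u|=1$, and put
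$$ZP=J_x\big(\delta_*^{-1}\langle u,\cdot-x\rangle P\big).$$
For the inner product of $|\cdot|_{t_*}$, the adjoint $Z^*$ equals $j\delta_*\partial_u$ on polynomials homogeneous of degree $j$ about $x$. In particular $\|Z\|\le m$.

Let $|P|_{t_*}=1$, and take $P'$ from (L) at $t_*$. Then $p_g(P')+|P'|_{t_*}\lesssim1$. Lemma 4(c) gives $p_g(ZP')\lesssim n^{m/2}$, so (S) gives $|QZP'|_{t_*}\lesssim\beta$. Since $P'$ is within $\eta(t_*)\lesssim\beta$ of $(I-Q)P$, we get $\|QZ(I-Q)\|\lesssim\beta$.

Take adjoints and use that $Q$ is graded. This gives, for $t=t_*$,
$$\|(I-Q)\,e^{-t}\partial_u\,Q\|\lesssim\beta\quad\text{in the operator norm of }|\cdot|_t.\tag{11}$$
The operator $(I-Q)\partial_uQ$ lowers degree by exactly one. The left side of (11) is therefore independent of $t$, and (11) holds at $t=t_g$.

At that scale, write $o(A)=\|(I-Q)AQ\|$. Then
$$o(AA')\le o(A)\|A'\|+\|A\|\,o(A').$$
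Translation by a vector $w$ is $\sum_{l<m}\partial_w^l/l!$, so it has $o\lesssim\beta$ when $|w|\le4\delta_g$. For $|y-x_g|\le2\delta_g$, the projection $\pi_{y,j}$ is the conjugate of $\pi_{x,j}$ by such a translation. Since $o(\pi_{x,j})=0$, we get $o(\pi_{y,j})\lesssim\beta$, as required.

*Step 3: the chosen subspace $V=V_{B_g}$ stays transverse to $\ker Q$.* We have $\rho_0/\delta_0\le e^{-\tau}\le\beta$. By Steps 1 and 2, $V$ is admissible and $\operatorname{def}(V)\lesssim\beta$.

Let $P\in V$ with $|P|_{t_g}=1$. By (L) and (8),
$$P\in C(\eta+|QP|_{t_g})\big(\sigma_{g+1}(x_g)+\mathcal B(x_g,\delta_g)\big).$$
Thus (A2) gives $1\lesssim\eta+|QP|_{t_g}$. Since $\eta\lesssim\varepsilon$, we conclude that
$$|P|_{t_g}\lesssim|QP|_{t_g}\qquad(P\in V).$$

For $P\in V$, each $P_j=\pi_{x,j}P$ is within $C\beta|P|_{t_g}$ of $V$. Hence
$$|P_j|_{t_g}\lesssim|QP_j|_{t_g}+\beta|P|_{t_g}.$$
Let $t_g\le t\le t_g+\tau/(8m)$. Multiply by $e^{(m-j)(t-t_g)}$ and sum over $j$ to get
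$$|P|_t\lesssim|QP|_t+\beta e^{\tau/8}|P|_t.$$
The last term can be absorbed, so
$$|P|_t\lesssim|QP|_t\qquad\big(P\in V,\ \ t_g\le t\le t_g+\tau/(8m)\big).\tag{12}$$

*Step 4: there is no early violation.* Suppose that $t_{g+1}-t_g\le\tau/(8m)$. Take the violation $(z,r)$ from (9), and let $t=-\log r\in[t_g,t_{g+1}]$.

Every $P\in V\cap(\sigma_{g+2}(z)+\mathcal B(z,r))$ lies in $\sigma_{g+3}(x)+C\mathcal B(x,r)$. By (10) and (12), $|P|_t\lesssim1+\varepsilon|P|_t$. Thus $|P|_{z,r}\le C$. Choosing $R$ larger than this constant contradicts the definition of a violation. The claim follows.

The gaps in the claim sum to at most $\tau$, so $b-a-2h<8m$. Therefore
$$N+1\le(mD+1)(2h+8m)\lesssim D\log(2nN).$$
This is false when $C_0$ is large. ∎

## 5. Proof of Theorem 1

Fix $N$ as in Proposition 7, and put $k^\#=(D+1)^{N+3}$.

**Proposition 8.** Let $E$ be finite. Let $X$ be a subspace of $\mathbb R^E$, with a norm whose unit ball consists of $k^\#$-consistent functions. There is a linear extension operator $T$ on $X$ with
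$$\|Tf\|\lesssim\kappa N^2n^m\|f\|_X.$$
Here $\kappa=2$ if $\dim X=1$, and $\kappa=2D(D+2)$ otherwise.

*Proof.* For a symmetric convex set $K\subset\mathcal P$, let $\mathcal N(K)$ be the convex hull of the maps $f\mapsto\ell(f)v$ with $\|\ell\|_{X^*}\le1$ and $v\in K$. We use three properties.

- Members of $\mathcal N(K)$ map the unit ball of $X$ into $K$.
- $\mathcal N(K+K')\subset\mathcal N(K)+\mathcal N(K')$.
- A linear map of rank $r$ that sends the unit ball into $K$ lies in $r\mathcal N(K)$. To see this, expand it in an Auerbach basis for the image of the unit ball.

Working with $\mathcal N$ avoids losing a factor of $D$ in every generation.

*Step 1: linear choices of jets.* Let $k=(D+1)^{N+2}$. For each $x\in\mathbb R^n$ we construct a linear map $\Phi_x:X\to\mathcal P$ such that
$$\Phi_xf\in\Gamma_k(x,f)\quad\text{whenever }\|f\|_X\le1/\lambda,$$
where $\lambda=1$ if $\dim X=1$, and $\lambda=D+2$ otherwise.

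The set $\Omega=\{(f,P)\in X\times\mathcal P:P\in\Gamma_k(x,f)\}$ is symmetric and convex. By Lemma 4(a), its projection to $X$ contains the unit ball. This settles the case $\dim X=1$.

In general, let $q$ be the gauge of $\Omega$ on its span $Y$, and let $Y_0=Y\cap(\{0\}\times\mathcal P)$. Take an Auerbach basis of $Y_0$ modulo the null space of $q$, and extend the coordinate functionals by Hahn–Banach. This gives a linear map $\Psi:Y\to Y_0$ with $q(\Psi w)\le Dq(w)$ on $Y$ and $q(w-\Psi w)=0$ on $Y_0$.

Let $s:X\to Y$ be a linear section, and set $(f,\Phi_xf)=(I-\Psi)sf$. If $w\in\Omega$ lies over $f$, then $w-sf\in Y_0$. So
$$q(f,\Phi_xf)=q((I-\Psi)w)\le D+1<\lambda,$$
as required.

Note that $(\Phi_zf)(z)=f(z)$ for $z\in E$. By Lemma 4(b), for $\delta\ge|x-y|$ the map $\Phi_x-\Phi_y$ sends the unit ball into $2\lambda(\sigma_0(y)+\mathcal B(y,\delta))$. Hence it lies in $\kappa\mathcal N(\sigma_0(y))+\kappa\mathcal N(\mathcal B(y,\delta))$.

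Combining this with (8) gives a transport rule. If $P:X\to\mathcal P$ satisfies $P-\Phi_x\in\mu\,\mathcal N(\sigma_g(x))$, with $g\le N$, and if $\delta\ge|x-y|$, then
$$P=\Phi_y+A+A',\qquad A\in(\mu+\kappa)\mathcal N(\sigma_{g+1}(y)),\quad A'\in2(\mu+\kappa)\mathcal N(\mathcal B(y,\delta)).\tag{13}$$

*Step 2: the standards.* Put $M_0=0$ and $M_{g+1}=(1+2/N)(M_g+\kappa)$. Then $M_g+\kappa\le M:=10N\kappa$ for $g\le N$. To each ball $B=B(x,\delta)$ of generation $g$ we attach a linear map
$$P_B\in\Phi_x+M_g\,\mathcal N(\sigma_g(x)).$$
At the root take $\Phi_{x_0}$. For a child $B'$ of $B$ centred at $y$, decompose $P_B$ by (13) and set
$$P_{B'}=\Phi_y+A+L_yA'=P_B-(I-L_y)A'.$$
By (A1), this map has the required form with constant $M_{g+1}$.

From now on we evaluate all maps at a fixed $f$ with $\|f\|_X\le1$, and omit $f$ from the notation. Write $B_i=B(y_i,r_i)$ for the children of $B$, and $P_i=P_{B_i}$. By (A1),
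$$P_i-P_B\in V_B,\qquad|P_i-P_B|_{y_i,\delta}\lesssim M.\tag{14}$$

These independently chosen jets are compatible:
$$B_i\cap B_l\ne\emptyset\ \Longrightarrow\ |P_i-P_l|_{y_i,r_i}\lesssim c^{-m}M.\tag{15}$$
To prove this, put $\rho=\rho(y_i)=r_i/c$, so that $|y_i-y_l|\le3r_i\le\rho$. It suffices to show that $|P_i-P_l|_{y_i,\rho}\lesssim M$. If $\rho>\delta$, this follows from (14). Otherwise (13) and (14) give
$$P_i-P_l\in V_B\cap2M\big(\sigma_{g+2}(y_i)+\mathcal B(y_i,\rho)\big).$$
Since $(y_i,\rho)$ is not a violation, the norm is at most $2RM$.

*Step 3: gluing.* We now work upwards from the leaves. For each ball $B$ of generation $g$ and radius $\delta$, we construct a function $F_B$ that is $C^m$ near $B$, is linear in $f$, and equals $f$ on $E\cap B$. It will satisfy, on $B$,
$$|\nabla^j(F_B-P_B)|\le KMn^j\delta^{m-j}\quad(j<m),\qquad|\nabla^mF_B|\le K'(N-g)Mn^m,\tag{16}$$
where $K$ and $K'$ depend only on $m$.

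Let $B$ be a leaf. If $B\cap E=\emptyset$, take $F_B=P_B$. If $B\cap E=\{y\}$, take $F_B=\Phi_y+A=P_B-A'$ from (13). This polynomial equals $f$ at $y$, because members of $\sigma_{g+1}(y)$ vanish at $y$. In both cases (16) holds if $K\ge2e^2$.

If $B$ is not a leaf, then $g<N$ by Proposition 7. Set $F_B=\sum\theta_iF_{B_i}$, which equals $f$ on $E\cap B$. Fix $z\in B$ and a child $B_l$ containing $z$, and put $r=c\rho(z)\le2c\delta$. For every child $B_i$ containing $z$, (15) and (16) give
$$|\nabla^j(F_{B_i}-P_l)(z)|\lesssim(K+c^{-m})Mn^jr^{m-j}\qquad(j<m).$$
Apply the Leibniz rule and Lemma 5 to $F_B-P_l=\sum\theta_i(F_{B_i}-P_l)$, and use (14). With $C_2$ independent of $c,K,K'$, we obtain
$$|\nabla^j(F_B-P_B)(z)|\le\big[2cC_2(K+c^{-m})+C_2\big]Mn^j\delta^{m-j}\qquad(j<m),$$
$$|\nabla^mF_B(z)|\le\max_{i:\,z\in B_i}|\nabla^mF_{B_i}(z)|+C_2(K+c^{-m})Mn^m .$$
The maximum has coefficient $1$ because the terms with no derivative on $\theta_i$ form a convex combination.

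Choose $c=\min(\frac18,\frac1{4C_2})$. Then choose $K\ge2e^2$ so large that the square bracket is at most $K$. Finally put $K'=C_2(K+c^{-m})$. This proves (16).

For the root $B$, put $Tf=P_B+\chi((\cdot-x_0)/\delta_0)(F_B-P_B)$. By (16), $\|Tf\|\lesssim NMn^m\lesssim\kappa N^2n^m$. ∎

**Proof of Theorem 1.** First let $E$ be finite.

For (a), take $X=\mathbb Rf$ with $\|f\|_X=1$; the case $f=0$ is trivial. The resulting bound is $N^2n^m\lesssim n^{3m-2}\log^2(2n)\lesssim n^{3m}$. Also $\log k^\#\lesssim D\log^2(2n)$.

For (b), write $\mathbb R^E=X\oplus\mathcal P|_E$ and give $X$ the norm $2\|\cdot\|_E$. Use Proposition 8 on $X$. On $\mathcal P|_E$, use a linear right inverse of the restriction map $\mathcal P\to\mathcal P|_E$. The resulting bound is $D^2N^2n^m\lesssim n^{5m}$.

Now let $E$ be arbitrary. Let $\Pi$ be a projection of $\mathcal P$ onto the polynomials vanishing on $E$. Choose a finite $E_0\subset E$ with the same vanishing polynomials. For each finite $E'$ with $E_0\subset E'\subset E$, take the extension $F$ of $f|_{E'}$ constructed above and replace it by $F-\Pi J_0F$. This preserves linearity, the seminorm and the values on $E$.

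Since $\max_{E_0}|P|$ is a norm on $\ker\Pi$, the jets at $0$ of these functions are bounded independently of $E'$. By Arzelà–Ascoli, the functions form a relatively compact subset of $C^{m-1}_{\rm loc}$. Take the limit along a fixed ultrafilter containing all tails of the directed set of such $E'$. The limit extends $f$ and obeys the same bound. In case (b) it is linear in $f$. ∎

## 6. Proof of Theorem 2

Fix any $k\ge1$. Put $q=n-1$ and $\varepsilon_i=(8k)^{-i}$, and use coordinates $(t,y)\in\mathbb R\times\mathbb R^q$. Define
$$E=\{(j\varepsilon_i,se_i):1\le i\le q,\ j=0,\dots,\varepsilon_i^{-1},\ |s|\le\varepsilon_q/4\},\qquad f(j\varepsilon_i,se_i)=(-1)^j\varepsilon_is^{m-1}.$$
This is well defined, because $f=0$ when $s=0$.

*Every extension is large.* Let $F$ extend $f$. The curve $u(t)=(\partial_{y_i}^{m-1}F(t,0))_{i\le q}$ is $\|F\|$-Lipschitz, and $u_i(j\varepsilon_i)=(m-1)!(-1)^j\varepsilon_i$. Each coordinate therefore has variation at least $2$ on $[0,1]$. Hence
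$$2q\le\int_0^1\sum_i|u_i'|\le\sqrt q\,\|F\|,$$
so $\|F\|\ge2\sqrt q$.

*Every $k$ points have a small extension.* Let $S\subset E$ with $\#S\le k$. Let $T_i$ be the set of $t$ such that $(t,se_i)\in S$ for some $s\ne0$. Let $I_i$ be the union of the intervals of length $\varepsilon_i$ centred at the points of $T_i$. The set $\bigcup_{l>i}I_l$ has measure at most $k\varepsilon_{i+1}=\varepsilon_i/8$.

We can therefore choose Lipschitz functions $\gamma_i$, supported in $I_i$, such that:

- $\gamma_i=(-1)^j\varepsilon_i$ within distance $\varepsilon_i/4$ of each $j\varepsilon_i\in T_i$;
- $|\gamma_i'|\le8$, and $\gamma_i'=0$ almost everywhere on $\bigcup_{l>i}I_l$.

Indeed, each transition interval has length $\varepsilon_i/4$, and at least half of it is available. It follows that $\sum_i|\gamma_i'|\le8$ almost everywhere.

Let $\varphi$ be a smooth probability density supported in $[-1,1]$. Put
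$$r(y)=\Big(\sum_iy_i^{2m}\Big)^{1/(2m)},\qquad G_i(t,y)=\int\gamma_i(t-r(y)w)\varphi(w)\,dw,\qquad F=\sum_iy_i^{m-1}G_i .$$
Then $F=f$ on $S$.

For $1\le j\le m$, the tensor $\nabla^j(r^{2m})$ is diagonal, with norm $\lesssim(\sum|y_i|^{4m-2j})^{1/2}\le r^{2m-j}$. The chain rule gives $|\nabla^jr|\lesssim r^{1-j}$ for $y\neq0$.

Regard $G_i$ as a function of $(t,r)$. Each of its derivatives of order $a\ge1$ has the form $r^{1-a}\int\gamma_i'(t-rw)\tilde\varphi(w)\,dw$, where $\tilde\varphi$ depends only on $\varphi$ and on the derivative taken. Hence
$$\sum_i|\nabla^aG_i|\lesssim r^{1-a}\quad(1\le a\le m),\qquad|\nabla^b(y_i^{m-1})|\lesssim r^{m-1-b}\quad(b<m).$$
Every nonzero term of $\nabla^mF$ puts at least one derivative on $G_i$. Thus $|\nabla^mF|\lesssim1$ off the line $y=0$. The same estimates show that all derivatives of order below $m$ extend continuously to that line. So $F\in C^{m-1,1}(\mathbb R^n)$ and $\|F\|\le C$.

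Thus $f/C$ is $k$-consistent, while each of its extensions has seminorm at least $2\sqrt{n-1}/C$. ∎

## 7. Proof of Theorem 3

We combine the clustering and Helly arguments used in [BM, S2] with a heavy-path decomposition. Note that $m,n\le D$.

**Lemma 9.** If $\#S=K\ge2$ and $f:S\to\mathbb R$ is $2^D$-consistent, then $f$ has an extension with $\|F\|\le\exp(\operatorname{poly}(D,\log K))$.

Theorem 3 follows from this lemma. Let $(k_1,C_1)$ be the valid pair from [CFI, Theorem 1.3], so that $k_1,C_1\le\exp(\operatorname{poly}(D))$. By the lemma, a $2^D$-consistent function becomes $k_1$-consistent after division by $\exp(\operatorname{poly}(D))$.

*Proof of Lemma 9.* Start with singletons, and repeatedly merge two clusters at minimal distance. This produces a binary tree of clusters. Let $d_v$ be the distance at which the cluster $v$ is formed. Merge distances are nondecreasing, so
$$d_v\le\operatorname{diam}v\le Kd_v,\qquad\operatorname{dist}(u,S\setminus u)\ge d_v\quad\text{for each child }u\text{ of }v.$$
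Let $\mathcal B_v$ be the convex hull of $\bigcup_{x\in v}\mathcal B(x,\operatorname{diam}v)$. These sets increase with $v$, and $\mathcal B_v\subset e\,\mathcal B(x,\operatorname{diam}v)$ for $x\in v$.

Write $x\wedge y$ for the smallest cluster containing $x$ and $y$. The *tree of* $S'\subset S$ is the binary tree with nodes $x\wedge y$, for $x,y\in S'$. A *field* on $S'$ is a family $(P_x)_{x\in S'}$ in $\mathcal P$ with $P_x(x)=f(x)$. Each $P_x$ ranges over an affine space of dimension $D-1$, whose Helly number is $D$.

*Step 1. If the tree of $S'$ has height at most $H$, then $S'$ carries a field with $P_x-P_y\in2eK^H\mathcal B_{x\wedge y}$ for all $x\ne y$.*

Put $w(v)=K^{h(v)}$, where $h(v)$ is the height of the subtree rooted at $v$ in the tree of $S'$. Put $\lambda_j=2(1+1/K)^j$. We show by induction on $j$ that every $j$-point set $S''\subset S'$ carries a field with
$$P_x-P_y\in\lambda_j\,w(x\wedge y)\,\mathcal B_{x\wedge y}.$$
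For $j\le2^D$, this follows from consistency and (2).

If $j>2^D$, the tree of $S''$ has a leaf $x$ of depth greater than $D$. Partition $S''\setminus\{x\}$ according to the value of $x\wedge y$. This gives more than $D$ classes $S_i$.

Let $C_i$ be the convex set of $P_x$ that extend to a field on $\{x\}\cup S_i$ with constant $\lambda_{j-1}$. By induction, any $D$ of these sets meet. By Helly's theorem they all meet. Combine the corresponding fields.

If $y,z$ lie in different classes, we may assume $x\wedge y\subsetneq x\wedge z=y\wedge z$. Then $w(x\wedge y)\le w(y\wedge z)/K$, so
$$P_y-P_z\in\lambda_{j-1}(1+1/K)\,w(y\wedge z)\,\mathcal B_{y\wedge z}.$$
This completes the induction.

*Step 2: reduction to small height.* At each internal node, call a child of largest size *heavy* and the other child *light*. Let $\bar v\in S$ be the point reached from $v$ by following heavy children. For each internal $v$ with light child $u$, draw an edge $e_v=\{\bar u,\bar v\}$. These edges form a spanning tree $\mathcal G$ of $S$, in which every cluster is connected.

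Put $H=D(1+\log_2K)$ and $\Lambda=2eK^H$. We claim that some field on $S$ satisfies
$$P_{\bar u}-P_{\bar v}\in\Lambda\mathcal B_v\quad\text{for every edge }e_v.\tag{17}$$

Suppose not. Take a minimal connected $S'\subset S$ on which the constraints (17), for the edges inside $S'$, have no solution. Every vertex of $S'$ has degree at most $D$ in $S'$. Otherwise, minimality and Helly's theorem, applied to the branches at that vertex, would give a solution.

A root-to-leaf path in the cluster tree takes at most $\log_2K$ light steps. So $\bar v$ takes at most $1+\log_2K$ values along it. If both children of $v$ meet $S'$, then $e_v$ lies in $S'$, by connectedness. This edge is incident to $\bar v$. Each value of $\bar v$ therefore accounts for at most $D$ such nodes.

Hence the tree of $S'$ has height at most $H$, which contradicts Step 1. This proves (17).

*Step 3: the extension.* For each internal $v$ with light child $u$, put
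$$\chi_v=1-\prod_{x\in u}\big(1-\chi((\cdot-x)/d_v)\big).$$
This function equals $1$ on $u$ and $0$ on $S\setminus u$. Define
$$F=P_{\bar S}+\sum_v\chi_v\,(P_{\bar u}-P_{\bar v}).$$
At each $x\in S$ the sum telescopes to $P_x(x)=f(x)$.

With the usual bump function $\chi$, we have $|\nabla^j\chi_v|\le\exp(\operatorname{poly}(D))(K/d_v)^j$ for $j\le m$. On the support of $\chi_v$, (17) gives
$$|\nabla^j(P_{\bar u}-P_{\bar v})|\le e^2\Lambda(Kd_v)^{m-j}.$$
There are $K-1$ terms. Therefore
$$\|F\|\le\exp(\operatorname{poly}(D))\,K^{m+1}\Lambda\le\exp(\operatorname{poly}(D,\log K)).\qquad∎$$
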